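\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\1{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\eps{\varepsilon}

\title{The three-dimensional Keller--Segel particle system without smoothing has a coagulation equation as its mean--field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} In dimension $d\geq3$, removing the smoothing from the Keller--Segel particle system yields a well--posed system of coalescing particles. We prove that this system does not converge to the parabolic--elliptic Keller--Segel model, however small the sensitivity and the time horizon. For $d=3$ we identify its limit, a chemotaxis system coupled with Smoluchowski's equation with additive kernel. We prove propagation of chaos towards this limit up to its blow--up time, for every sensitivity, at the rate $\sqrt{\log N/N}$.

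\noindent\textbf{Classification:} 60K35, 60H30, 82C22, 35Q92.

\section{Introduction}

In the Keller--Segel description of chemotaxis, a density $\rho$ of cells on $\R^d$ climbs the gradient of a chemical $c$ which the cells themselves emit:
\begin{equation}\label{KS}
\partial_t\rho=\tfrac12\Delta\rho-\chi\nabla\cdot(\rho\nabla c),\qquad \alpha\,\partial_t c=\Delta c+\rho,\qquad \rho(0,\cdot)=\rho_0 .
\end{equation}
Here $\chi>0$ and $\alpha\geq0$. In the parabolic--elliptic case $\alpha=0$ one has $\nabla c=K\star\rho$, where $K=\nabla\Phi$ and $\Phi$ is the Newtonian potential, $-\Delta\Phi=\delta_0$. Equation \eqref{KS} is then the formal mean--field limit of $N$ Brownian particles which attract each other with the force $\frac\chi NK$. A basic question is whether this limit holds when the force is not smoothed.

For $d=1$ and $\alpha=1$, Jabir, Talay and Toma\v{s}evi\'c \cite{JTT} give a positive answer for the corresponding non--Markovian system, and they raise the problem of higher dimensions. For $d=2$ and $\alpha>0$, Fournier and Toma\v{s}evi\'c \cite{FT1,FT2} obtain convergence along subsequences when $\chi$ is small. For $d=2$ and $\alpha=0$, positive answers are due to Fournier and Jourdain \cite{FJ} and Tardy \cite{Tardy} along subsequences, and to Bresch, Jabin and Wang \cite{BJW} with a rate on the torus.

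For $d\geq3$, the derivations of \eqref{KS} that we know keep a smoothing which disappears slowly as $N$ grows: see Stevens \cite{Stevens}, Huang and Liu \cite{HL}, Olivera {\it et al.} \cite{ORT} and Chen {\it et al.} \cite{CWY}. The smoothing can be dispensed with for the \emph{repulsive} force in dimension three, see Li, Liu and Yu \cite{LLY} and Li and Liu \cite{LL}. For the attractive force without noise, Nguyen and Serfaty \cite{NS} exhibit collisions.

The purpose of this paper is to settle the question for $\alpha=0$ and $d\geq3$. The answer is negative, and for $d=3$ we find the equation which replaces \eqref{KS}. The mechanism is the following. Two groups of $m$ and $k$ particles have relative velocity $\chi(m+k)K/N$. The inward flux of this field through any sphere centred at the origin is $\chi(m+k)/N$. This is the recombination rate of Langevin \cite{Langevin}, see also Debye \cite{Debye}. Each particle thus undergoes a number of collisions of order one per unit of time. When $d\geq3$, particles which have collided cannot separate, and a cluster of $m$ particles diffuses $m$ times more slowly than a single one. Collisions therefore remain visible in the limit.

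Coagulation equations have been derived from Brownian particles by Lang and Nguyen \cite{LN} and by Hammond and Rezakhanlou \cite{HR}. In these works a reaction range, tuned to $N$, is part of the model, and there is no long range force. Here the particles are points, and a single singular force produces both the mean field and the coagulation.

Section~\ref{sec:main} contains the statements and a description of the method. Section~\ref{sec:prelim} contains the key estimates. The theorems on the particle system are proved in Section~\ref{sec:proofs}, and the limit equation is solved in the Appendix.

From now on $\alpha=0$. The letter $C$ stands for constants which may change from line to line. They never depend on the smoothing parameter $\delta$, and they depend on $N$ only in Section~\ref{sec:existence}.

\section{Main results}\label{sec:main}

Let $d\geq3$. Let $\theta$ be a smooth radial probability density supported in the unit ball. Set $\theta_\delta=\delta^{-d}\theta(\cdot/\delta)$, $\Phi_\delta=\Phi\star\theta_\delta$ and $K_\delta=\nabla\Phi_\delta$. Then $\nabla\cdot K_\delta=-\theta_\delta$. By Newton's theorem, $\Phi_\delta(x)$ and $K_\delta(x)$ are obtained from $\Phi(x)$ and $K(x)$ by multiplication by numbers in $[0,1]$, which equal $1$ when $|x|\geq\delta$.

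Let $X^{i,N}_0$, $1\leq i\leq N$, be i.i.d.\ with density $\rho_0$. Let $W^i$ be independent Brownian motions, independent of these variables. The usual smoothed particle system is
\begin{equation}\label{smooth}
dX^{i,N,\delta}_t=\frac\chi N\sum_{j=1}^NK_\delta(X^{i,N,\delta}_t-X^{j,N,\delta}_t)\,dt+dW^i_t,\qquad X^{i,N,\delta}_0=X^{i,N}_0 .
\end{equation}
The system without smoothing is
\begin{equation}\label{PS}
\begin{cases}
\displaystyle dX^{i,N}_t=\frac\chi N\sum_{j=1}^NK(X^{i,N}_t-X^{j,N}_t)\1_{\{X^{j,N}_t\neq X^{i,N}_t\}}dt+\frac1{M^{i,N}_t}\sum_{j=1}^N\1_{\{X^{j,N}_t=X^{i,N}_t\}}dW^j_t,\\[2mm]
M^{i,N}_t:=\#\{j:\ X^{j,N}_t=X^{i,N}_t\}.
\end{cases}
\end{equation}
By a solution we mean a continuous adapted process with two properties. First, particles which have met stay together. Second, if $0=\tau_0<\tau_1<\cdots$ are the successive times of new meetings, then \eqref{PS} holds on every compact subinterval of $[\tau_k,\tau_{k+1})$. The first theorem shows that the sticking rule is forced by \eqref{smooth}.

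\begin{theorem}\label{th:existence}
For $d\geq3$ and $N\geq2$, the system \eqref{PS} has a pathwise unique strong solution. For all $i$ and $T$, $\sup_{t\leq T}|X^{i,N,\delta}_t-X^{i,N}_t|\to0$ in probability as $\delta\to0$.
\end{theorem}

Set $\mu^N=\frac1N\sum_i\delta_{X^{i,N}}$ and denote its time marginals by $\mu^N_t$.

\begin{theorem}\label{th:failure}
Let $d\geq3$, $\chi>0$ and $T>0$. Let $\rho_0$ be bounded with a finite second moment. Let $\bar\rho\in C([0,T];L^1(\R^d))$ be a bounded nonnegative weak solution to \eqref{KS}. There is no subsequence along which $\mu^N_t$ converges weakly in probability to $\bar\rho_t$ for every $t\in[0,T]$.
\end{theorem}

We now take $d=3$ and describe the true limit. Its unknowns are the densities $f_m(t,x)$ of clusters made of $m\geq1$ particles:
\begin{equation}\label{CKS}
\begin{cases}
\displaystyle\partial_tf_m=\frac1{2m}\Delta f_m-\chi\nabla\cdot(f_m\nabla c)+\frac\chi2\sum_{k+l=m}(k+l)f_kf_l-\chi\sum_{k\geq1}(m+k)f_mf_k,\\[2mm]
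\displaystyle c=\Phi\star\rho,\qquad\rho=\sum_{m\geq1}mf_m,\qquad f_m(0,\cdot)=\rho_0\1_{\{m=1\}}.
\end{cases}
\end{equation}
With $n:=\sum_mf_m$, the cell density satisfies
\begin{equation}\label{moments}
\partial_t\rho=\tfrac12\Delta n-\chi\nabla\cdot(\rho\nabla c),\qquad\text{and}\qquad\frac d{dt}\int n=-\chi\int\rho\,n .
\end{equation}
Thus $\Delta n$ takes the place of $\Delta\rho$ in \eqref{KS}. We assume:
\begin{equation}\label{H}\tag{H}
\rho_0\text{ is a positive probability density on $\R^3$ and $\log\rho_0$ is Lipschitz.}
\end{equation}
Such a density is bounded.

\begin{definition}
A regular solution on $[0,T]$ is a family of continuous nonnegative functions which solves \eqref{CKS} classically for $t>0$ and satisfies, for some $C,\beta,L>0$,
\begin{equation}\label{regular}
f_m(t,x)\leq Ce^{-\beta m}\rho_0(x),\qquad|\nabla f_m(t,x)|\leq Lm\,f_m(t,x).
\end{equation}
\end{definition}

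\begin{theorem}\label{th:pde}
Assume \eqref{H} and let $\chi>0$. There exist $T^*\in[(e\chi\|\rho_0\|_\infty)^{-1},\infty]$ and a unique solution to \eqref{CKS} on $[0,T^*)$ which is regular on $[0,T]$ for all $T<T^*$, such that either $T^*=\infty$ or $\sup_{t<T^*}\|\rho_t\|_\infty=\infty$.
\end{theorem}

A regular solution defines a process $(X,M)$ with values in $\R^3\times\{1,2,\dots\}$:
\begin{equation}\label{NL}
\begin{cases}
dX_t=\chi\nabla c(t,X_t)\,dt+M_t^{-1/2}dW_t,\qquad X_0\sim\rho_0,\quad M_0=1,\\
M\text{ jumps from $m$ to $m+k$ at rate }\chi(m+k)f_k(t,X_t).
\end{cases}
\end{equation}
We will check that it does not explode and that $\P(X_t\in dx,M_t=m)=mf_m(t,x)dx$. It is thus a non--linear process in McKean's sense. Our principal result is the following.

\begin{theorem}\label{th:chaos}
Let $d=3$ and $\chi>0$. Assume \eqref{H} and let $f$ be a regular solution on $[0,T]$. Then $\mu^N$ converges in probability, in $\mathcal P(C([0,T];\R^3))$, to the law of $X$. Moreover, for each $p\geq1$ there exists $C$ such that
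\begin{equation}\label{rate}
\E\Big|\frac1N\sum_{i=1}^N\prod_{k=1}^p\varphi_k(X^{i,N}_{t_k},M^{i,N}_{t_k})-\E\prod_{k=1}^p\varphi_k(X_{t_k},M_{t_k})\Big|^2\leq C\,\frac{\log N}N
\end{equation}
for all $N\geq2$, all $0<t_1<\dots<t_p\leq T$ and all functions $\varphi_k(x,m)$ which are bounded by $1$ and $1$-Lipschitz in $x$.
\end{theorem}

\begin{remark}
The choice $\varphi=1/m$ shows that the number of clusters is $N\int n_t+O(\sqrt{N\log N})$. By \eqref{moments}, a positive proportion of the particles has coalesced at every positive time. Up to the logarithm, the rate \eqref{rate} is that of independent samples.
\end{remark}

\begin{remark}
By Theorem~\ref{th:existence}, there is a sequence $\delta^*_N>0$ such that the empirical measure of the smoothed system \eqref{smooth} also converges to the law of $X$ whenever $\delta_N\leq\delta_N^*$. Some lower bound on the smoothing parameter is therefore necessary in order to derive \eqref{KS} from \eqref{smooth}. We do not identify the limit for $d\geq4$ or after $T^*$, and we do not treat $\alpha>0$.
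\end{remark}

The proofs rest on an auxiliary smoothed system in which clusters merge at a rate equal to the rate at which their attraction contracts volumes. The two effects cancel in the Liouville equation. Consequently the Poisson measure with intensity $Nf$ almost solves this equation, without the two--body corrector which is needed in \cite{HR}. We compare the particles with this measure by an $L^2$ estimate on the \emph{backward} equation. Its solution takes values in $[0,1]$, so that concentrated configurations, on which an attractive force cannot be controlled, only cost their Poisson probability.

Several ingredients are borrowed. The comparison with a time dependent product measure goes back to Yau \cite{Yau}, and the backward $L^2$ computation is that of the Feynman--Kac bound in \cite[Appendix 1]{KL}. The cancellations in the error term and the integration by parts which lowers its singularity follow Jabin and Wang \cite{JW}. Liouville's theorem for Newtonian attraction is also the basis of gravitational allocation \cite{CPPR}. The use of the dispersion of a group of particles is standard in the planar case, see \cite{FJ}.

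\section{Preliminaries}\label{sec:prelim}

\subsection{An auxiliary particle system}

In this subsection $d\geq3$. A cluster is a point $z=(x,a)$ with a position $x\in\R^d$ and a species $a=(m,m^*)$. Here $m\geq1$ is the number of its particles and $m^*\in\{0,\dots,m\}$ is the number of those which carry a mark. Species are added coordinatewise, and $m_i,m',\dots$ denote the masses of $a_i,a',\dots$. Marks do not influence the motion. They only serve to follow trajectories in Theorem~\ref{th:chaos}; in Sections~\ref{sec:existence} and~\ref{sec:failure} all species have $m^*=0$.

Let $\Gamma$ be the set of finite unordered families $\xi=(z_i)$ of clusters. We equip it with the measure $d\xi=\sum_{q\geq0}\frac1{q!}dz_1\cdots dz_q$, where $dz$ is the product of the Lebesgue and counting measures. This measure satisfies Mecke's formula
\[
\int_\Gamma\sum_i\psi(z_i,\xi\setminus z_i)\,d\xi=\int_\Gamma\int\psi(z,\xi)\,dz\,d\xi .
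\]
Let $\Gamma_N=\{\xi:\sum_im_i=N\}$. Up to permutations, it is a finite union of Euclidean spaces. Integrals of functions of $\xi$ are taken over $\Gamma_N$ unless otherwise indicated.

Fix $\delta>0$. The auxiliary system $Y=(Y^1,\dots,Y^N)$ starts from $(X_0^{i,N})$, each particle being a cluster. The $i$-th cluster is driven by the mean of the Brownian motions of its particles and by the drift
\[
b_i=\frac\chi N\sum_{j\neq i}m_jK_\delta(x_i-x_j).
\]
Clusters $i$ and $j$ merge at rate $\frac\chi N(m_i+m_j)\theta_\delta(x_i-x_j)$. They then form a cluster of species $a_i+a_j$ at their centre of mass, and the new configuration is called $\xi^{ij}$. The configuration $\xi_t$ of $Y_t$ is a Markov process on $\Gamma_N$. Its generator has smooth bounded coefficients:
\[
\cA v=\sum_i\Big(\frac{\Delta_iv}{2m_i}+b_i\cdot\nabla_iv\Big)+\frac\chi N\sum_{i<j}(m_i+m_j)\theta_\delta(x_i-x_j)\big(v(\xi^{ij})-v(\xi)\big).
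\]
For a family of functions $g=(g_a)$ set
\[
Q_a(g)=\frac{\chi m}2\sum_{a'+a''=a}g_{a'}g_{a''},\qquad
Q^\delta_a(g)(x)=\frac{\chi m}2\sum_{a'+a''=a}\int\theta_\delta(y)\,g_{a'}\big(x+\tfrac{m''}my\big)g_{a''}\big(x-\tfrac{m'}my\big)dy .
\]

\begin{lemma}\label{lem:adjoint}
Let the $g_a$ be $C^2$ and let $G(\xi)=\prod_iNg_{a_i}(x_i)$. The formal adjoint of $\cA$ satisfies
\[
\cA^*G=\sum_iN\Big[\frac{\Delta g_{a_i}}{2m_i}-b_i\cdot\nabla g_{a_i}+Q^\delta_{a_i}(g)\Big](x_i)\prod_{j\neq i}Ng_{a_j}(x_j).
\]
\end{lemma}

\begin{proof}
The drift contributes $-\sum_ib_i\cdot\nabla_iG-G\sum_i\nabla_i\cdot b_i$. Since
\[
-\sum_i\nabla_i\cdot b_i=\frac\chi N\sum_{i<j}(m_i+m_j)\theta_\delta(x_i-x_j),
\]
the last term cancels the loss term of the jumps. By Mecke's formula, the gain term tested against $v$ equals
\[
\frac12\int_\Gamma G(\xi)\iint\frac{\chi(m'+m'')}N\,\theta_\delta(x'-x'')\,N^2g_{a'}(x')g_{a''}(x'')\,v(\xi\cup z)\,dz'dz''d\xi,
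\]
where $z=(x,a)$ results from merging $z'$ and $z''$. The map $(x',x'')\mapsto(x,x'-x'')$ preserves Lebesgue measure. The expression is thus $\int_\Gamma\int G(\xi)NQ^\delta_a(g)(x)v(\xi\cup z)\,dz\,d\xi$, and we use Mecke's formula once more.
\end{proof}

\subsection{The reference Poisson measure}\label{sec:poisson}

Until the end of Section~\ref{sec:prelim} we work under the hypotheses of Theorem~\ref{th:chaos}. Since $-\Delta c=\rho$, the system \eqref{CKS} reads
\begin{equation}\label{nondiv}
\cL_mf_m=\frac{\chi m}2\sum_{k=1}^{m-1}f_kf_{m-k},\qquad\cL_m:=\partial_t-\frac1{2m}\Delta+\chi\nabla c\cdot\nabla+\chi mn .
\end{equation}
By \eqref{regular}, the functions $n$, $\rho$ and $\nabla c$ are bounded and Lipschitz in $x$. The equations may be summed and integrated, so that \eqref{moments} holds and $\int\rho_t=1$.

Fix $0<t_1<\dots<t_p\leq T$ and functions $\varphi_k(x,m)\in[\frac13,\frac23]$ which are $1$-Lipschitz in $x$. We mark all the particles of $Y$ at time $0$. At each time $t_k$, $k<p$, each cluster independently keeps its marks with probability $\varphi_k(x,m)$, and otherwise loses all of them.

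Accordingly, we define bounded functions $f_a\geq0$ by induction on $m$. They solve the linear equations $\cL_mf_a=Q_a(f)$ between the times $t_k$, with $f_a(0)=\rho_0\1_{\{a=(1,1)\}}$ and
\[
f_a(t_k)=\varphi_k(\cdot,m)f_a(t_k-)+\1_{\{m^*=0\}}(1-\varphi_k(\cdot,m))f_m(t_k),\qquad k<p .
\]
By induction and linear uniqueness, $\sum_{m^*}f_{(m,m^*)}=f_m$. The functions $\log\varphi_k$ and $\log(1-\varphi_k)$ are $3$-Lipschitz. Lemma~\ref{lem:loglip} in the Appendix therefore gives
\[
\nabla f_a(t,x)=f_a(t,x)\,u(t,z),\qquad|u(t,z)|\leq Cm,
\]
where $u=0$ if $f_a(t,\cdot)\equiv0$. Here and below the constants depend on $p$, but not on the $t_k$ or the $\varphi_k$. We write $u_i=u(t,z_i)$.

Let $\Pi_t$ be the law of the Poisson process with intensity $\nu(dz)=Nf_a(t,x)dz$. Its density on $\Gamma$ is
\[
G_t(\xi)=e^{-N\int n_t}\prod_iNf_{a_i}(t,x_i).
\]
The compensated Poisson integrals are $I_1(\psi)=\sum_i\psi(z_i)-\int\psi\,d\nu$ and
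\[
I_2(\kappa)=\sum_{i\neq j}\kappa(z_i,z_j)-\sum_i\int\big(\kappa(z_i,z)+\kappa(z,z_i)\big)\nu(dz)+\iint\kappa\,d\nu\,d\nu .
\]
Set
\[
V_j=\frac1N\sum_{i\neq j}\Phi_\delta(x_j-x_i)u_i-(\Phi_\delta\star\nabla n)(x_j),\qquad U=I_2(\kappa),\quad\kappa(z,z')=\frac{m'}N\Phi_\delta(x-x')\,u(z)\cdot u(z').
\]

\begin{lemma}\label{lem:defect}
For $\delta\leq1$ and $t\notin\{0,t_1,\dots,t_{p-1}\}$, one has on $\Gamma_N$
\[
\cA^*G_t-\partial_tG_t=\chi\sum_jm_j\nabla_j\cdot(G_tV_j)-\chi UG_t+e_t,\qquad\int|e_t|\leq CN\delta .
\]
\end{lemma}

\begin{proof}
By the mean value theorem, $\sum_{m^*}|Q^\delta_{(m,m^*)}(f)-Q_{(m,m^*)}(f)|\leq C\delta m^3e^{-\beta m}\rho_0^2$. By Mecke's formula, replacing $Q^\delta$ by $Q$ in Lemma~\ref{lem:adjoint} thus changes $\cA^*G_t$ by at most $CN\delta$ in $L^1$. After this replacement, the equation for $f_a$ and \eqref{moments} give $\cA^*G_t-\partial_tG_t=RG_t$, where
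\[
R=-\sum_ib_i\cdot u_i+\chi\sum_im_in(x_i)+\chi\sum_i\nabla c(x_i)\cdot u_i-\chi N\int\rho\,n .
\]
On the other hand, $\nabla_j\cdot(G_tV_j)=G_t(\nabla_j\cdot V_j+u_j\cdot V_j)$. Since $K_\delta$ is odd and $\Delta\Phi_\delta=-\theta_\delta$,
\[
\chi\sum_jm_j\nabla_j\cdot V_j=-\sum_ib_i\cdot u_i+\chi\sum_jm_j(\theta_\delta\star n)(x_j).
\]
Since $\sum_af_au=\nabla n$ and $\sum_amf_au=\nabla\rho$, the definition of $I_2$ gives
\[
\sum_jm_ju_j\cdot V_j-U=\sum_i(\theta_\delta\star\nabla c)(x_i)\cdot u_i-N\int(\theta_\delta\star\rho)\,n .
\]
Add the first identity to $\chi$ times the second. The result differs from $R$ by at most $CN\delta$, because $n,\rho,\nabla c$ are Lipschitz and $\sum_im_i=N$.
\end{proof}

\subsection{The key estimate}

We use two deviation inequalities, valid for $s\geq1$ with universal constants. The first one is Bernstein's:
\begin{equation}\label{Bernstein}
\Pi_t\Big(|I_1(\psi)|>C\big(\sqrt s\,\|\psi\|_{L^2(\nu)}+s\|\psi\|_\infty\big)\Big)\leq2e^{-s}.
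\end{equation}
By integration, the $L^s(\Pi_t)$ norm of $I_1(\psi)$ is bounded by a threshold of the same form. For the second one, let $\kappa$ be any bounded kernel and $\|\kappa\|_*=\sup_z(\|\kappa(z,\cdot)\|_{L^2(\nu)}+\|\kappa(\cdot,z)\|_{L^2(\nu)})$. Then
\begin{equation}\label{GLZ}
\Pi_t\Big(|I_2(\kappa)|>C\big(s\|\kappa\|_{L^2(\nu\otimes\nu)}+s^{3/2}\|\kappa\|_*+s^2\|\kappa\|_\infty\big)\Big)\leq Ce^{-s}.
\end{equation}
Indeed, let $Z_1,\dots,Z_q$ be i.i.d.\ with law $P$ and let $\tilde\kappa$ be a bounded kernel, centred in each variable. Gin\'e, Lata\l a and Zinn \cite[Theorem 3.3]{GLZ}, combined with the decoupling inequality of \cite{dlPMS}, give this bound for $\sum_{i\neq j}\tilde\kappa(Z_i,Z_j)$, with $qP$ in place of $\nu$. (We bound their operator norm by the $L^2$ norm.) Take $P=\nu/q$, completed by an atom at a cemetery point where $\kappa=0$. Let $\tilde\kappa$ be the centred version of $\kappa$, whose three norms are at most four times those of $\kappa$. As $q\to\infty$ the sum converges in law to $I_2(\kappa)$, and \eqref{GLZ} follows.

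Define
\[
\Psi_t=N^{-3/4}\sum_im_i|b_i-\chi\nabla c(t,x_i)|,\qquad H_t=\sum_jm_j^3|V_j|^2+|U|+\Psi_t,\qquad\cD_t(v)=\int\sum_i\frac{|\nabla_iv|^2}{m_i}\,G_t .
\]

\begin{proposition}\label{prop:static}
There exist $C$ and $N_0$ such that, for $N\geq N_0$, $\delta\leq e^{-N}$, $t\leq T$, $\log N\leq A\leq N^{1/100}$ and every Lipschitz function $v:\Gamma_N\to[0,1]$,
\[
\int H_tv^2G_t\leq N^{-1/2}\cD_t(v)+CA\int v^2G_t+N^Ce^{-A/5}.
\]
\end{proposition}

\begin{proof}
We drop the index $t$. Set $r=N^{-1/3}$, $\ell=N^{-3/4}$, $\bar m=8A/\beta$ and $\iota(z)=\1_{\{m\leq\bar m\}}$. Then $\delta<\ell<r$ and
\begin{equation}\label{heavy}
\sum_{m>\bar m}m^3f_m\leq Ce^{-4A}\rho_0\leq CN^{-3}e^{-A}\rho_0 .
\end{equation}
Introduce the far fields
\[
\hat b(x)=\frac1NI_1\big(\iota\,mK(x-\cdot)\1_{\{|x-\cdot|>r\}}\big),\qquad\hat V(x)=\frac1NI_1\big(\iota\,u\,\Phi(x-\cdot)\1_{\{|x-\cdot|>r\}}\big),
\]
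and $\hat U=I_2(\hat\kappa)$, where $\hat\kappa(z,z')=\kappa(z,z')\iota(z)\iota(z')\1_{\{|x-x'|>\ell\}}$.

\smallskip\noindent\textbf{Step 1. A set of good configurations.} Let $\cG\subset\Gamma$ be defined by the conditions
\begin{itemize}
\item[(a)] $\max_im_i\leq\bar m$ and $\sum_im_i^3\leq CN$;
\item[(b)] each $x_i$ has at most $CA$ other points within distance $2r$;
\item[(c)] $\max_i|\hat b(x_i)|\leq CA^2N^{-1/3}$;
\item[(d)] $\sum_im_i^3|\hat V(x_i)|^2\leq CA$;
\item[(e)] $|\hat U|\leq CA$.
\end{itemize}
We claim that $\Pi(\cG^c)\leq Ce^{-A}$ if these constants are large enough.

For (a), use \eqref{heavy}, and \eqref{Bernstein} with $\psi=\iota m^3$ and $s=A$.

For (b) and (c), note that $z_i$ does not contribute to the quantity evaluated at $x_i$. The mass of $\nu$ is at most $N\leq e^A$. By Mecke's formula it thus suffices to apply \eqref{Bernstein} at a fixed point $x$ with $s=2A$. In (b), the ball has $\nu$-measure at most $C$. In (c), $\|\psi\|_{L^2(\nu)}\leq C\sqrt{N/r}=CN^{2/3}$ and $\|\psi\|_\infty\leq CAN^{2/3}$.

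For (d), let $q=\lceil A\rceil$. Since $\Phi$ is locally square integrable in $\R^3$,
\[
\sup_x\|\hat V(x)\|_{L^{2q}(\Pi)}\leq C\big(\sqrt{A/N}+A^2N^{-2/3}\big)\leq C\sqrt{A/N}.
\]
H\"older's inequality for the sum and Mecke's formula give
\[
\E_\Pi\Big[\1_{\text{(a)}}\Big(\sum_im_i^3|\hat V(x_i)|^2\Big)^q\Big]\leq(CN)^{q-1}\int m^3\,\E_\Pi|\hat V(x)|^{2q}\,\nu(dz)\leq(CA)^q,
\]
and Markov's inequality applies.

For (e), use \eqref{GLZ} with $s=A$ and the bounds $\|\hat\kappa\|_{L^2(\nu\otimes\nu)}\leq C$, $\|\hat\kappa\|_*\leq CA^2N^{-1/2}$, $\|\hat\kappa\|_\infty\leq CA^3N^{-1/4}$.

\smallskip\noindent\textbf{Step 2. A pointwise bound on $\cG\cap\Gamma_N$.} Let $S=\sum_{i\neq j}|x_i-x_j|^{-2}\1_{\{|x_i-x_j|\leq r\}}$. We bound the near fields and their compensators by absolute values, and the compensators of the masses above $\bar m$ by \eqref{heavy}. First,
\[
|V_j-\hat V(x_j)|\leq\frac{CA}N\sum_{i\neq j}\frac{\1_{\{|x_i-x_j|\leq r\}}}{|x_i-x_j|}+Cr^2 .
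\]
By (a), (b), (d) and the Cauchy--Schwarz inequality, $\sum_jm_j^3|V_j|^2\leq CA+CA^6N^{-2}S$. Next, $|x|^{-1}\leq\ell|x|^{-2}$ when $|x|\leq\ell$, so that (a) gives
\[
|U-\hat U|\leq CA^3N^{-1}\ell S+CN\ell^2 .
\]
Finally, (a) and (c) give $\Psi\leq CN^{1/4}(A^2N^{-1/3}+r)+CA^2N^{-7/4}S$. Altogether,
\begin{equation}\label{pointwise}
H\leq CA+CA^6N^{-7/4}S\qquad\text{on }\cG\cap\Gamma_N .
\end{equation}

\smallskip\noindent\textbf{Step 3. Close pairs.} The condition $\max_im_i\leq\bar m$ does not involve the positions. Under this condition $|u_i|\leq CA\leq C/r$. Let $\zeta$ be a $1/r$-Lipschitz function with $\1_{\{|x|\leq r\}}\leq\zeta\leq\1_{\{|x|\leq2r\}}$. Apply Hardy's inequality $\int_{\R^3}|x-y|^{-2}g^2\,dx\leq4\int_{\R^3}|\nabla g|^2dx$, in the variable $x_i$, to $g=v\sqrt G\,\zeta(x_i-x_j)$. Summing over $i\neq j$, we get
\[
\int_{\{\max m_i\leq\bar m\}}Sv^2G\leq CNA\,\cD(v)+Cr^{-2}\int\#\{(i,j):i\neq j,\ |x_i-x_j|\leq2r\}\,v^2G .
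\]
The number of pairs is at most $CNA$ on $\cG$ and at most $N^2$ elsewhere. Therefore
\[
A^6N^{-7/4}\int_{\cG\cap\Gamma_N}Sv^2G\leq CA^7N^{-3/4}\cD(v)+CA^7N^{-1/12}\int v^2G+N^Ce^{-A}.
\]
Since $A^7\leq N^{7/100}\leq N^{1/12}$, this and \eqref{pointwise} give the desired bound for the integral over $\cG\cap\Gamma_N$.

\smallskip\noindent\textbf{Step 4. Bad configurations.} Everywhere on $\Gamma_N$ one has $H\leq N^C(1+\sum_{i\neq j}|x_i-x_j|^{-2})$. As $|x|^{-5/2}$ is locally integrable in $\R^3$, Mecke's formula gives $\int H^{5/4}G\leq N^C$. Since $v\leq1$, H\"older's inequality bounds the integral of $Hv^2G$ over $\Gamma_N\setminus\cG$ by $N^C\Pi(\cG^c)^{1/5}$. Step 1 ends the proof.
\end{proof}

\section{The particle system and its mean--field limit}\label{sec:proofs}

\subsection{Existence: Proof of Theorem \ref{th:existence}}\label{sec:existence}

Here $N$ is fixed and we write $X$ for $(X^{i,N})_{i\leq N}$. We treat three processes at once, all denoted by $Y$: the smoothed system \eqref{smooth}; the auxiliary system; and, with $\delta=0$, the solution to \eqref{PS} with a fixed partition into clusters. The last one is defined as long as the distances between clusters stay bounded away from zero, since its coefficients are then Lipschitz.

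For $B\subset\{1,\dots,N\}$, let $\bar Y^B$ be the mean of $(Y^i)_{i\in B}$ and let $D^B=\sum_{i\in B}|Y^i-\bar Y^B|^2$. Suppose that the particles of $B$ stay at distance at least $r>\delta$ from the others. Then they merge only among themselves. Since $K_\delta$ is odd, $\bar Y^B$ is continuous and
\begin{equation}\label{bary}
d\bar Y^B=\frac\chi{N|B|}\sum_{i\in B,\,j\notin B}K(Y^i-Y^j)\,dt+\frac1{|B|}\sum_{i\in B}dW^i .
\end{equation}
The jumps of $D^B$ are nonpositive and its martingale part has bracket at most $4D^Bdt$. The internal forces contribute $\frac\chi N\sum_{i,j\in B}(Y^i-Y^j)\cdot K_\delta(Y^i-Y^j)$ to its drift, and each term of this sum is nonpositive. If $D^B>N\delta^2$, the diameter of the group lies in $(\delta,2\sqrt{D^B}]$. Hence, for some $c_0>0$,
\begin{equation}\label{disp}
\text{drift of }D^B\ \leq\ C+Cr^{1-d}\sqrt{D^B}-c_0(D^B)^{1-d/2}\1_{\{D^B>N\delta^2\}}.
\end{equation}

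\paragraph*{Step 1. Uniform continuity.} We claim that for each $\eps>0$ there exist $h,\delta_0>0$ such that, for $\delta\leq\delta_0$ and every finite stopping time $\sigma$,
\begin{equation}\label{aldous}
\P\Big(\sup_{t\leq h}\max_i|Y^i_{\sigma+t}-Y^i_\sigma|>\eps\Big)\leq\eps .
\end{equation}
When $\delta=0$, only times in the interval of definition are considered.

Let $\Lambda\geq2$ and $r_0>\delta$. For some $r\in\{r_0(4\Lambda)^k:0\leq k\leq N^2\}$, no mutual distance at time $\sigma$ belongs to $(r,4\Lambda r]$. The particles then split into groups of diameter at most $r$, at mutual distances larger than $4\Lambda r$. Stop at time $\sigma+h$, or earlier if a particle has moved by $\Lambda r$. By \eqref{bary} and \eqref{disp}, at that time each group $B$ satisfies
\[
\E\big[|\bar Y^B-\bar Y^B_\sigma|^2+D^B\,\big|\,\mathcal F_\sigma\big]\leq Nr^2+C(\Lambda,r_0)h\qquad(h\leq1).
\]
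If a particle of $B$ has moved by $\Lambda r$, then $|\bar Y^B-\bar Y^B_\sigma|+\sqrt{D^B}\geq(\Lambda-1)r$. The probability that this happens for some group is at most $2N(N+C(\Lambda,r_0)hr_0^{-2})/(\Lambda-1)^2$. Choose $\Lambda$ large, then $r_0$ so small that $\Lambda r\leq\eps$ in all cases, and then $h$ small. This proves \eqref{aldous}.

\paragraph*{Step 2. Construction.} Suppose that $X$ is constructed up to $\tau_k<\infty$, and solve \eqref{PS} with the partition of time $\tau_k$. Let $\sigma_r$ be the first time after $\tau_k$ at which two distinct clusters are within distance $r$. Set $\tau_{k+1}=\lim_{r\downarrow0}\sigma_r$. Apply \eqref{aldous} at $\sigma_r\wedge T$, and let $r\to0$ and then $\eps\to0$. This shows that $X$ a.s.\ has a left limit at $\tau_{k+1}$ on $\{\tau_{k+1}\leq T\}$. At least two clusters coincide in this limit. We merge those which do and start again. There are at most $N-1$ such steps, and pathwise uniqueness holds at each of them.

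\paragraph*{Step 3. Convergence.} Let $Y$ be the smoothed or the auxiliary system. We prove by induction on $k$ that $\sup_{t\leq\tau_k\wedge T}|Y_t-X_t|\to0$ in probability as $\delta\to0$. Assume this for $k$ and fix $r>0$. Work on $[\tau_k,\sigma_r\wedge T]$ and stop when $\max_i|Y^i-X^i|$ exceeds a number $r_1\leq r/4$.

Let $B$ be a cluster of $X_{\tau_k}$. Then \eqref{bary} and \eqref{disp} hold for $Y$ with $r/2$ in place of $r$, and $D^B\leq Nr_1^2$. If $r_1$ is small enough, depending on $r$, It\^o's formula and \eqref{disp} show that the drift of $(D^B)^2$ is negative when $D^B>N\delta^2$. Otherwise it is at most $C(r)\delta^2$. By the maximal inequality for supermartingales and the induction hypothesis, $\sup D^B\to0$ in probability.

Now $X$ also satisfies \eqref{bary}, and $K$ is Lipschitz on $\{|x|\geq r/2\}$. Gronwall's lemma shows that the means $\bar Y^B$ converge uniformly to the positions of the clusters of $X$. In particular the probability of stopping tends to zero, and the convergence holds up to $\sigma_r\wedge T$. Finally $\sigma_r\wedge T\uparrow\tau_{k+1}\wedge T$ as $r\downarrow0$. The remaining interval is handled by \eqref{aldous} and the continuity of $X$. This proves Theorem~\ref{th:existence}. \qed

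\begin{lemma}\label{lem:aux}
As $\delta\to0$, the auxiliary system converges to \eqref{PS} in probability, uniformly on $[0,T]$. If $\rho_0$ is bounded, then for each $t$ and $i$ the mass of the cluster of $Y^i_t$ converges in probability to $M^{i,N}_t$.
\end{lemma}

\begin{proof}
The first claim was proved in Step 3. Lemma~\ref{lem:adjoint} with $g\equiv1$ gives $\cA^*G\leq CG$. By the maximum principle, the density of $\xi_t$ is bounded by $Ce^{Ct}$, uniformly in $\delta$. The probability that $|Y_t|\leq R$ and that two distinct clusters are within distance $r$ is thus at most $C(t,R)r^d$. It follows that, with probability tending to one, two particles are in the same cluster of $Y_t$ if and only if they coincide in $X_t$.
\end{proof}

\subsection{Failure of the Keller--Segel limit: Proof of Theorem \ref{th:failure}}\label{sec:failure}

The drift $\chi K\star\bar\rho$ is bounded, so $\bar\rho$ satisfies the classical virial and entropy identities
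\begin{align}
\int|x|^2\bar\rho_T+\chi(d-2)\int_0^T\!\!\iint\Phi(x-y)\bar\rho_s(x)\bar\rho_s(y)\,dx\,dy\,ds&=\int|x|^2\rho_0+d\,T,\label{virial}\\
\int\bar\rho_t\log\bar\rho_t+\frac12\int_0^t\!\!\int\frac{|\nabla\bar\rho_s|^2}{\bar\rho_s}\,ds&=\int\rho_0\log\rho_0+\chi\int_0^t\!\!\int\bar\rho_s^2\,ds,\label{entropy}
\end{align}
in which all terms are finite. Suppose that the convergence holds along a subsequence. By Lemma~\ref{lem:aux}, it also holds for the auxiliary systems with some $\delta=\delta_N\to0$. In this proof $\mu^N_t$ denotes their empirical measures. We show that \eqref{virial} forbids coalescence, whereas \eqref{entropy} requires it.

\paragraph*{Step 1. There are few mergers.} Let $N\gamma^N_t$ be the expected number of clusters at time $t$. It is nonincreasing in $t$. Mergers decrease $\sum_im_i|x_i|^2$, and $x\cdot K(x)=-(d-2)\Phi(x)$. It\^o's formula thus gives
\[
\E\int|x|^2d\mu^N_t+\chi(d-2)\int_0^t\E\iint_{|x-y|\geq\delta}\Phi(x-y)\,d\mu^N_s\,d\mu^N_s\,ds\leq\int|x|^2\rho_0+d\int_0^t\gamma^N_s\,ds .
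\]
In particular the second moments are bounded. Take $t=T$. By lower semicontinuity and Fatou's lemma, the lower limit of the left-hand side is at least the left-hand side of \eqref{virial}. Hence $\int_0^T\gamma^N_sds\to T$, and $\gamma^N_t\to1$ for every $t<T$. By the Cauchy--Schwarz inequality, $\frac1N\E\sum_i(m_i-1)(1+|x_i|)\to0$ at such times. For every continuous $\psi$ with at most linear growth, it follows that
\begin{equation}\label{monomers}
\frac1N\E\sum_i\psi(x_i(t))\quad\text{and}\quad\frac1N\E\sum_{i:\,m_i(t)=1}\psi(x_i(t))\quad\text{both tend to}\quad\int\psi\,\bar\rho_t .
\end{equation}

\paragraph*{Step 2. An entropy inequality.} Fix $t\in(0,T)$ and let $G=\prod_iNm_i^{-2}$. Since $\sum_{k<m}k^{-2}(m-k)^{-2}\leq Cm^{-2}$, Lemma~\ref{lem:adjoint} gives
\[
0\leq\cA^*G\leq CG\sum_i(m_i-1).
\]
Let $F_s$ be the density of $\xi_s$ and let $h=F_s/G$. As $F$ solves a parabolic system with bounded coefficients and bounded initial data, it is bounded and belongs to $L^2(0,T;H^1)$. For the convex function $\eta(h)=h\log(h+\eps)$, the chain rule and the convexity inequality for the jumps give
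\[
\frac d{ds}\int\eta(h)G=\int G\,h\,\cA(\eta'(h))\leq\int\big(h\eta'(h)-\eta(h)\big)\cA^*G-\frac12\int\eta''(h)\sum_i\frac{|\nabla_ih|^2}{m_i}G .
\]
Here $0\leq h\eta'-\eta\leq h$ and $\eta''\geq1/(h+\eps)$. Integrate in time and let $\eps\downarrow0$. With $\cH_t=\int F_t\log(F_t/G)$ we obtain
\begin{equation}\label{yau}
\cH_t+\frac12\int_0^t\!\!\int\sum_{i:\,m_i=1}\frac{|\nabla_iF_s|^2}{F_s}\,ds\leq\cH_0+CNt(1-\gamma^N_t).
\end{equation}

\paragraph*{Step 3. Passage to the limit.} Since $F_0=N!\prod_i\rho_0(x_i)$, Stirling's formula gives $\cH_0/N\to\int\rho_0\log\rho_0-1$.

Let $\phi$ be a continuous probability density with $|\log\phi|\leq C(1+|x|)$, and let $\eps\in(0,1)$. The function $G'=G\,\eps^{\#\{i:\,m_i\geq2\}}\prod_i\phi(x_i)$ has integral at most $e^{N(1+\eps)}$. By Jensen's inequality, $\int F_t\log(F_t/G')\geq-N(1+\eps)$. With Step 1, this yields $\liminf\cH_t/N\geq\int\bar\rho_t\log\phi-1-\eps$. Optimizing over $\phi$ and $\eps$, we get $\liminf\cH_t/N\geq\int\bar\rho_t\log\bar\rho_t-1$.

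For $\psi\in C_c^\infty(\R^d;\R^d)$ one has $|\nabla_iF|^2/F\geq2\psi(x_i)\cdot\nabla_iF-|\psi(x_i)|^2F$. Integrating by parts and using \eqref{monomers},
\[
\liminf\frac1N\int\sum_{i:\,m_i=1}\frac{|\nabla_iF_s|^2}{F_s}\geq\sup_\psi\int(-2\nabla\cdot\psi-|\psi|^2)\bar\rho_s=\int\frac{|\nabla\bar\rho_s|^2}{\bar\rho_s}.
\]
By \eqref{yau} and Fatou's lemma, the left-hand side of \eqref{entropy} is at most $\int\rho_0\log\rho_0$. This contradicts $\chi\int_0^t\int\bar\rho_s^2\,ds>0$. \qed

\subsection{Comparison with the Poisson measure}

We return to $d=3$ and to the marked auxiliary system of Section~\ref{sec:poisson}.

\begin{proposition}\label{prop:compare}
There exist $C$ and $N_0$ such that, for $N\geq N_0$, $\delta\leq e^{-N}$, $t\leq T$, $\log N\leq A\leq N^{1/200}$ and every measurable set $E\subset\Gamma$,
\begin{equation}\label{compare}
\P(\xi_t\in E)\leq e^{CA}\,\Pi_t(E)^{1/2}+e^{-A},
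\end{equation}
and
\begin{equation}\label{drift}
\P\Big(\int_0^T\Psi_s(\xi_s)\,ds\geq CA\Big)\leq4e^{-A}.
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{compare}, set $v_s(\xi)=\P(\xi_t\in E\,|\,\xi_s=\xi)$. For \eqref{drift}, set $t=T$ and
\[
v_s(\xi)=\E\Big[\Theta\Big(\int_s^T\Psi_{s'}(\xi_{s'})\,ds'\Big)\,\Big|\,\xi_s=\xi\Big],\qquad\Theta(x)=\frac1{1+e^{B-x}},
\]
where $B$ will be chosen below. In both cases $0\leq v\leq1$ and, between the times $t_k$,
\[
\partial_sv+\cA v=-g,\qquad0\leq g\leq\Psi v .
\]
Indeed $g=0$ in the first case. In the second case $g=\Psi_s\,\E[\Theta'(\int_s^T\Psi)\,|\,\xi_s=\cdot\,]$, and $0\leq\Theta'\leq\Theta$.

Set $y(s)=\int v_s^2G_s$. As $\delta>0$, the function $g$ and the coefficients of $\cA$ are bounded. Hence, locally in time away from $t$ and the $t_k$, $v$ belongs to $W^{1,2}_{q,\mathrm{loc}}$ for all $q<\infty$ and $\nabla v$ is bounded. Since $G$ and $\nabla G$ are integrable, the integrations by parts below are justified by a spatial cut-off. Moreover $v$ is continuous in $L^1_{\mathrm{loc}}$, and $G$ in $L^1$, up to the ends of each time interval.

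One has $\cA(v^2)-2v\cA v\geq\sum_i|\nabla_iv|^2/m_i$. Therefore
\[
y'\geq\cD_s(v)-\int v^2(\cA^*G-\partial_sG)-2\int\Psi v^2G .
\]
We insert Lemma~\ref{lem:defect} and observe that
\[
\chi\int v^2\sum_jm_j\nabla_j\cdot(GV_j)=-2\chi\int v\sum_jm_jV_j\cdot\nabla_jv\;G\leq\frac12\cD_s(v)+2\chi^2\int\sum_jm_j^3|V_j|^2v^2G .
\]
Thus $y'\geq\frac12\cD_s(v)-C\int H_sv^2G-CN\delta$. By Proposition~\ref{prop:static}, for $N$ large,
\begin{equation}\label{ode}
y'(s)\geq-C_1A'y(s)-N^{C_1}e^{-A'/5}\qquad\text{for every }A'\in[\log N,N^{1/100}].
\end{equation}

At a time $t_k$, $k<p$, one has $v_{t_k-}=P_kv_{t_k}$, where $P_k$ is the Markov kernel which removes marks. This kernel preserves the total mass. By the marking theorem for Poisson processes, it maps $\Pi_{t_k-}$ to $\Pi_{t_k}$. Jensen's inequality then gives $y(t_k-)\leq y(t_k)$.

We use \eqref{ode} with $A'=A(s):=C_2Ae^{10C_1s}$, where $C_2\geq1$ is a constant. This is allowed for $N$ large. Since $C_1\int_0^sA(s')ds'\leq A(s)/10$, Gronwall's lemma gives
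\[
y(0)\leq e^{A(T)/10}y(t)+TN^{C_1}e^{-C_2A/10}.
\]
The density of $\xi_0$ on $\Gamma_N$ is $N!\,e^NN^{-N}G_0\leq e\sqrt N\,G_0$. Hence $(\E v_0(\xi_0))^2\leq e\sqrt N\,y(0)$. As $A\geq\log N$, a large enough $C_2$ leads to
\[
\E\,v_0(\xi_0)\leq e^{C_3A}y(t)^{1/2}+e^{-A}.
\]
In the first case $y(t)\leq\Pi_t(E)$, which proves \eqref{compare}. In the second case $y(T)\leq e^{-2B}$ and $\P(\int_0^T\Psi\geq B)\leq2\,\E v_0(\xi_0)$. The choice $B=(C_3+1)A$ proves \eqref{drift}.
\end{proof}

\subsection{Propagation of chaos: Proof of Theorem \ref{th:chaos}}

\subsubsection{Tightness}

By Lemma~\ref{lem:aux}, we can choose $\delta=\delta_N\leq e^{-N}$ such that $\sup_{t\leq T}|Y^1_t-X^{1,N}_t|\to0$ in probability. Let $b^i$ be the drift of the cluster which contains particle $i$. Then
\[
Y^1_t=X^{1,N}_0+\chi\int_0^t\nabla c(s,Y^1_s)\,ds+Z_t+R_t .
\]
Here $Z$ is a continuous martingale whose coordinates have $1$-Lipschitz brackets. There are fewer than $N$ jumps, each of size at most $\delta$, so that
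\[
\sup_{t\leq T}|R_t|\leq N\delta+J^1,\qquad J^i:=\int_0^T|b^i_s-\chi\nabla c(s,Y^i_s)|\,ds .
\]
Now $\frac1N\sum_iJ^i=N^{-1/4}\int_0^T\Psi_s(\xi_s)ds$. By exchangeability and \eqref{drift} with $A=\log N$,
\[
\E[1\wedge J^1]\leq\E\Big[1\wedge\frac1N\sum_iJ^i\Big]\leq CN^{-1/4}\log N+\frac4N .
\]
Since $\nabla c$ is bounded, Kolmogorov's criterion applies to $Y^1-R$. The laws of $X^{1,N}$ are thus tight. By \cite[Proposition 2.2]{Sznitman}, so are the laws of $\mu^N$.

\subsubsection{Convergence}

By tightness, it only remains to prove \eqref{rate}, which identifies the finite dimensional marginals of any limit point. Write $\varphi_k=6[(\frac12+\frac{\varphi_k}6)-\frac12]$ and expand the products. We may thus assume that $\varphi_k\in[\frac13,\frac23]$, as in Section~\ref{sec:poisson}.

\paragraph*{Step 1. The limit process.} The forward equation of \eqref{NL}, up to a possible explosion of $M$, is
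\begin{equation}\label{forward}
\cL_mq_m=\chi m\sum_{k=1}^{m-1}q_kf_{m-k}.
\end{equation}
This system is triangular and each of its equations has bounded coefficients. By Duhamel's formula, its solutions in $L^1$ are determined by their initial values. By \eqref{nondiv}, $q_m=mf_m$ is a solution. Hence $\P(X_t\in dx,M_t=m)=mf_m(t,x)dx$. Since $\int\rho_t=1$, there is no explosion.

Now set $f^*_m=\sum_{m^*}m^*f_{(m,m^*)}$. Multiply the equation for $f_a$ by $m^*$ and sum. This shows that $f^*$ solves \eqref{forward} between the times $t_k$. It starts from $\rho_0\1_{\{m=1\}}$ and is multiplied by $\varphi_k$ at time $t_k$, $k<p$. Let $\psi(z)=m^*\varphi_p(x,m)$. By the Markov property,
\[
\omega:=\E\prod_{k=1}^p\varphi_k(X_{t_k},M_{t_k})=\sum_m\int\varphi_p(x,m)f^*_m(t_p,x)\,dx=\frac1N\int\psi\,d\nu,
\]
where $\nu$ is the intensity of $\Pi_{t_p}$.

\paragraph*{Step 2. The rate.} Let $\Omega(\xi)=\frac1N\sum_i\psi(z_i)$, so that $\Omega-\omega=I_1(\psi)/N$. By \eqref{regular}, for $|\lambda|\leq\beta/2$,
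\[
\log\E_{\Pi_{t_p}}e^{\lambda I_1(\psi)}=\int(e^{\lambda\psi}-1-\lambda\psi)\,d\nu\leq CN\lambda^2 .
\]
For a fixed $C'$ and $N$ large, the event $E=\{|\Omega-\omega|>C'\sqrt{\log N/N}\}$ thus satisfies $\Pi_{t_p}(E)\leq2N^{-C'^2/(4C)}$. Take $C'$ large and apply \eqref{compare} with $A=\log N$. We get $\P(\xi_{t_p}\in E)\leq2/N$. As $\Omega\in[0,1]$ on $\Gamma_N$,
\[
\E|\Omega(\xi_{t_p})-\omega|^2\leq C\frac{\log N}N,\qquad\text{uniformly in }\delta\leq e^{-N}.
\]
Let $m^i_t$ be the mass of the cluster of $Y^i_t$. Given the unmarked system, particle $i$ is still marked at time $t_p$ with probability $\prod_{k<p}\varphi_k(Y^i_{t_k},m^i_{t_k})$. The conditional expectation of $\Omega(\xi_{t_p})$ is therefore
\[
\frac1N\sum_{i=1}^N\prod_{k=1}^p\varphi_k(Y^i_{t_k},m^i_{t_k}),
\]
and it obeys the same estimate by Jensen's inequality. Let $\delta\to0$ with $N$ fixed and use Lemma~\ref{lem:aux}. This proves \eqref{rate} for large $N$. The other values of $N$ are covered by increasing $C$. \qed

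\section{Appendix}

We prove Theorem~\ref{th:pde}. The first lemma applies to marked species and, with $m^*=0$, to \eqref{nondiv}.

\begin{lemma}\label{lem:loglip}
Let $n$ and $\nabla c$ be bounded and uniformly Lipschitz in $x$. Let $L(t)$ solve $L'=\chi\|D^2c_t\|_\infty L+\chi\|\nabla n_t\|_\infty$. Let $g_a\geq0$ be bounded solutions to $\cL_mg_a=Q_a(g)$. If $|\nabla g_a|\leq mL(t)g_a$ for all $a$ at the initial time, then the same holds at all later times.
\end{lemma}

\begin{proof}
Say that $g\geq0$ is $l$-log-Lipschitz if $g(x)\leq e^{l|x-y|}g(y)$ for all $x,y$. This is equivalent to $|\nabla g|\leq lg$ and is preserved by sums and integrals. Let the initial time be $0$. The Feynman--Kac formula reads
\[
g_a(t,x)=\E\Big[g_a(0,Z^x_0)e^{-\chi m\int_0^tn(s',Z^x_{s'})ds'}+\int_0^tQ_a(g)(s,Z^x_s)e^{-\chi m\int_s^tn(s',Z^x_{s'})ds'}ds\Big].
\]
Here $Z^x$ runs backward in time from $Z^x_t=x$, with drift $-\chi\nabla c$ and additive noise. The map $x\mapsto Z^x_s$ is Lipschitz with constant $e_{s,t}=\exp(\chi\int_s^t\|D^2c\|_\infty)$. By induction on $m$, $Q_a(g)(s,\cdot)$ is $mL(s)$-log-Lipschitz. Each term under the expectation is thus log-Lipschitz in $x$, with constant
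\[
mL(s)e_{s,t}+\chi m\int_s^t\|\nabla n_{s'}\|_\infty e_{s',t}\,ds'=mL(t).\qedhere
\]
\end{proof}

Let $w$ be the multiple of $\rho_0\star\theta$ with $\sup w=1$. By \eqref{H}, $w$ is comparable to $\rho_0$ and $|\nabla w|+|\Delta w|\leq Cw$. For $J\leq\infty$, the system of order $J$ consists of the equations \eqref{nondiv} for $m\leq J$, the sums defining $n$ and $\rho$ being restricted to $m\leq J$. We consider initial data such that, for some $B_0,\beta_0,L_0>0$,
\begin{equation}\label{data}
0\leq f_m(0)\leq B_0m^{-3}e^{-\beta_0m}w,\qquad|\nabla f_m(0)|\leq L_0mf_m(0).
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $f\geq0$ solve the system of order $J$ on $[0,T]$ with data \eqref{data}. If $J=\infty$, assume \eqref{regular} with some constants. If $J<\infty$, assume that $(f_m+|\nabla f_m|)/w$ is bounded. Suppose that $\|\rho_t\|_1+\|\rho_t\|_\infty\leq R$ on $[0,T]$. Then
\[
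f_m(t)\leq B_0e^{\lambda t}m^{-3}e^{-\beta m}w,\qquad|\nabla f_m(t)|\leq Lmf_m(t).
\]
Here $\lambda$ depends only on $R,\chi,w$. The constants $\beta>0$ and $L$ depend only on these quantities, on $B_0,\beta_0,L_0$ and on an upper bound for $T$.
\end{lemma}

\begin{proof}
Since $\|\nabla c\|_\infty\leq CR$, one has $\frac12|\Delta w|+\chi|\nabla c\cdot\nabla w|\leq C_Rw$. Set $\gamma=\chi(eR+1)$, $\lambda=C_R+14\gamma$ and $B(t)=B_0e^{\lambda t}$. Set $\beta(t)=\beta_1e^{-\gamma t}$, where $0<\beta_1\leq\beta_0\wedge1$ and $2B(T)\beta_1\leq1$. We prove by induction on $m$ that
\[
f_m\leq\bar f_m:=B(t)m^{-3}e^{-\beta(t)m}w .
\]
Write $\beta=\beta(t)$. Separate the terms $k\leq1/\beta$ from the others, for which we use the induction hypothesis:
\[
\sum_{k\leq m/2}ke^{\beta k}f_k\leq e\rho+B(t)\sum_{k>1/\beta}k^{-2}\leq eR+1 .
\]
For $k\leq m/2$ one has $(1-k/m)^{-3}\leq1+14k/m$, whence $\bar f_{m-k}-\bar f_m\leq ke^{\beta k}(\beta+14/m)\bar f_m$. Consequently
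\[
\frac{\chi m}2\sum_{k=1}^{m-1}f_kf_{m-k}-\chi mn\bar f_m\leq\chi m\sum_{k\leq m/2}f_k(\bar f_{m-k}-\bar f_m)\leq\gamma(\beta m+14)\bar f_m .
\]
On the other hand, $\cL_m\bar f_m-\chi mn\bar f_m\geq(\lambda+\gamma\beta m-C_R)\bar f_m=\gamma(\beta m+14)\bar f_m$. Thus $\cL_m\bar f_m\geq\cL_mf_m$, and the maximum principle gives $f_m\leq\bar f_m$.

Let $L(t)$ be as in Lemma~\ref{lem:loglip}, with $L(0)=L_0$. That lemma and the preceding bound give $\|\nabla n_t\|_\infty+\|\nabla\rho_t\|_\infty\leq CL(t)$. Split the singular integral defining $D^2c$ at the radii $(e+\|\nabla\rho\|_\infty)^{-1}$ and $1$. This gives the usual bound $\|D^2c\|_\infty\leq C(1+R)\log(e+\|\nabla\rho\|_\infty)$. Hence $L'\leq CL\log(e+L)$, which bounds $L$ on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pde}]
\emph{Local existence.} Consider data \eqref{data} and $J<\infty$. The non--linearity is locally Lipschitz from the space with norm $\sum_{m\leq J}\|(|f_m|+|\nabla f_m|)/w\|_\infty$ to $(wL^\infty)^J$. The heat semigroups map the second space to the first with norm $O(t^{-1/2})$. Duhamel's formula thus gives a local solution, which persists as long as this norm is finite. It is classical for $t>0$, and nonnegative by induction on $m$.

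Take $R=4B_0(1+\|w\|_1)$ and $T_0=\lambda^{-1}\log2$. As long as $t\leq T_0$ and the hypothesis of Lemma~\ref{lem:apriori} holds, its conclusion gives $\|\rho_t\|_1+\|\rho_t\|_\infty\leq\frac{\pi^2}{12}R<R$. By continuity, the solution exists on $[0,T_0]$ and satisfies the bounds of the lemma uniformly in $J$. For each $m$, the functions $f_m$ are then uniformly Lipschitz in $x$ and, by Duhamel's formula, uniformly H\"older in $t$. Let $J\to\infty$ along a subsequence and use dominated convergence. We obtain a solution of order $\infty$ which satisfies \eqref{regular}. It is classical for $t>0$ by Schauder's estimates.

\emph{Uniqueness.} Theorem~\ref{th:chaos} was proved for an arbitrary regular solution. With $p=1$, it identifies each $mf_m(t,\cdot)$ as a limit of the particle system. Regular solutions are therefore unique, and there is a maximal time $T^*$.

\emph{Continuation.} Suppose that $T^*<\infty$ and that $\rho$ is bounded on $[0,T^*)$. Since $\|\rho_t\|_1=1$, Lemma~\ref{lem:apriori} shows that $f(t)$ satisfies \eqref{data} with constants independent of $t<T^*$. Local existence from a time close to $T^*$ then contradicts maximality.

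\emph{Lower bound on $T^*$.} The numbers $c_m=m^{m-1}/m!$ satisfy Cayley's recursion $(m-1)c_m=\frac m2\sum_{k<m}c_kc_{m-k}$. Drop the term $\chi mnf_m$ in \eqref{nondiv}. By induction and the maximum principle, $\|f_m(t)\|_\infty\leq c_m(\chi t)^{m-1}\|\rho_0\|_\infty^m$. Since $c_m\leq e^m$, the continuation criterion gives $T^*\geq(e\chi\|\rho_0\|_\infty)^{-1}$.
\end{proof}

\end{document}
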